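\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\def\PP{\mathbb P}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\Q{\mathbb Q}
\def\Bk{\operatorname{Bk}}

\begin{document}

\title[Symplectic curves and the Coolidge--Nagata problem]{Symplectic plane curves, Euler characteristic and the Coolidge--Nagata problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C\subseteq\PP^2$ be a singular symplectic curve of arbitrary degree. We prove that if $\PP^2\setminus C$ has non-positive Euler characteristic then $C$ is equisingularly isotopic to a complex curve. This gives symplectic versions of the theorems of Abhyankar--Moh--Suzuki and Lin--Zaidenberg. We also prove the symplectic Coolidge--Nagata conjecture for rational cuspidal curves whose complement contains a contractible symplectic curve, or two disjoint symplectic annuli which do not end at the same points. An average of twisted signatures takes the place of the logarithmic Bogomolov--Miyaoka--Yau inequality.
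\end{abstract}

\maketitle

\section{Main results and strategy}

Let $C\subseteq \PP^2$ be a \emph{symplectic curve} in the sense of Golla and Starkston \cite{GS}, i.e.\ a closed symplectic surface with finitely many singular points, each modelled on a singularity of a complex plane curve. Such curves are, up to a small isotopy, the reduced pseudoholomorphic curves. An \emph{isotopy} will mean an equisingular isotopy through symplectic curves. An irreducible curve is \emph{Cremona equivalent to a line} if blowups, blowdowns and deformations of the symplectic form turn it into a line in $\PP^2$.

The Coolidge--Nagata conjecture says that every complex rational cuspidal plane curve is Cremona equivalent to a line. Palka \cite{Pa} proved it for curves with at least three cusps, and Koras and Palka \cite{KP} proved it in general. The hypothesis is topological, so one may ask whether the complex structure is needed, and more strongly whether every symplectic rational cuspidal curve is isotopic to a complex one. Positive answers were given for curves of degree at most seven and for curves whose only singularity is a cone over a torus knot \cite{GS,GK}.

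The algebraic arguments depend on the logarithmic Bogomolov--Miyaoka--Yau (BMY) inequality, which is not known for symplectic pairs. Its most frequently used consequence is that an affine surface of log general type has positive Euler characteristic. Our main result supplies this consequence for symplectic plane curves and solves the isotopy problem in the corresponding range. We write $e$ for the Euler characteristic.

\begin{theorem}\label{thm:1}
Let $C\subseteq\PP^2$ be a symplectic curve, with any number of components and arbitrary singularities. If $e(\PP^2\setminus C)\leq 0$ then $C$ is isotopic to a complex curve. Moreover, every component of $C$ is rational and Cremona equivalent to a line.
\end{theorem}

Some bound on $e$ is needed: Orevkov's symplectic octic \cite[\S 8]{GS} is not isotopic to a complex curve, and its complement has Euler characteristic $4$.

\begin{corollary}\label{cor}
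Let $\bar E\cup A\subseteq \PP^2$ be a symplectic curve with two components, such that $\bar E$ is rational and cuspidal (possibly smooth) and $A\setminus \bar E$ is contractible. Then $\bar E\cup A$ is isotopic to a complex curve and $\bar E$ is Cremona equivalent to a line. If $\bar E$ is a line then, after the isotopy, $A\setminus \bar E$ is given in suitable polynomial coordinates on $\C^2$ by $x^a=y^b$ with $a,b$ coprime.
\end{corollary}

Indeed, the complement of $\bar E\cup A$ has Euler characteristic zero, and the last statement follows from \cite{AM,Su,ZL}. The corollary applies, for example, whenever the first two multiplicities of a cusp add up to $\deg\bar E$: one takes for $A$ the pseudoholomorphic tangent line.

The second theorem reaches curves whose complement is of log general type. It is a symplectic counterpart of the bound $n\leq 1$ in \cite[Theorem 1.3]{Pa}.

\begin{theorem}\label{thm:2}
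Let $\bar E\cup A_1\cup A_2\subseteq\PP^2$ be a symplectic curve with three components, where $\bar E$ is rational and cuspidal. Assume that $A_1\setminus\bar E$ and $A_2\setminus \bar E$ are disjoint and homeomorphic to $\C^*$, and that $A_1\cap\bar E\neq A_2\cap \bar E$. Then $\bar E$ is Cremona equivalent to a line.
\end{theorem}

These results fall short of the full symplectic Coolidge--Nagata conjecture, because we do not prove that such auxiliary curves exist. Their novelty is in the symplectic category. For complex curves with $e\leq 0$ see de Jong--Steenbrink \cite{dJS} and Gurjar--Parameswaran \cite{GP}, and for contractible curves on acyclic surfaces see Miyanishi--Tsunoda \cite{MT}. The closest symplectic result is that of Li and Ning \cite{LN}, who deform a connected symplectic divisor $D$ to a K\"ahler one when $K+D$ has negative area. We make no assumption on $K+D$.

The strategy is as follows. Let $(X,D)\to(\PP^2,C)$ be a log resolution. A homological relation among the components of $D$ gives, after blowing up, two disjoint homologous effective divisors. For a complex curve they would be fibers of a pencil. No pencil is available here, but the complement of the two divisors has characters of every large prime order. If $e(\PP^2\setminus C)\leq 0$ then the intersection forms twisted by these characters are negative definite. Averaging their signatures gives an identity (Section \ref{sec:twisted}) all of whose terms are non-negative on a minimal model. Hence they all vanish, and this produces a ruling which meets $D$ at most twice (Section \ref{sec:min}). For Theorem \ref{thm:2} there is a two-dimensional space of relations, and we choose one which vanishes on a branching component of $D$. This lowers the relevant Euler characteristic from $1$ to $0$.

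Signatures of branched covers are a classical obstruction to configurations of surfaces, see Gilmer \cite{Gi}, and they were applied to symplectic curves in \cite{RS,GK}. Knot-theoretic proofs of the theorems of \cite{AM,Su,ZL} were given by Rudolph \cite{Ru} and Neumann--Rudolph \cite{NR}. The link between averaged signatures and logarithmic Chern numbers appears in the work of Borodzik \cite{Bo} and, for covers of large prime degree, of Urz\'ua \cite{Ur}. Our use of minimal models follows the theory of peeling \cite[\S 2.3]{Mi}.

\section{Preliminaries}

\subsection{Symplectic curves}
A \emph{surface} $X$ is a closed rational symplectic $4$-manifold. We denote its canonical class by $K$ and its second Betti number by $\rho$. Its intersection form has signature $(1,\rho-1)$, and $K^2+e(X)=12$. For $a\in H_2(X;\mathbb R)$ we put $p_a(a)=1+\frac12a\cdot(K+a)$.

We use the birational geometry of symplectic curves developed in \cite[\S\S 2--3]{GS}. A symplectic curve is holomorphic for some tame almost complex structure $J$, and a finite union of $J$-holomorphic curves becomes a symplectic curve after a small isotopy. Blowups and blowdowns transform such configurations as in the complex case, up to isotopy and deformation of the symplectic form.

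We always fix a tame $J$ for which the configuration at hand is holomorphic, and we choose it again after each blowup or blowdown. A \emph{curve} on $X$ is an irreducible $J$-holomorphic curve, and a \emph{divisor} is a linear combination of curves. An \emph{$n$-curve} is an embedded sphere of square $n$. A class is \emph{nef} if it is non-negative on all curves. The following facts are standard.

\begin{enumerate}[(S1)]
\item Distinct curves meet positively and the adjunction formula holds. In particular, a curve $A$ with $A^2<0$ and $K\cdot A<0$ is a $(-1)$-curve.
\item If an integral class $a$ satisfies $a^2-K\cdot a\geq 2n\geq 0$ and $K-a$ is neither zero nor effective, then $a$ is zero or is the class of an effective divisor through any $n$ given points \cite{Ta,LL}.
\item A $0$-curve is a fiber of a \emph{ruling} $X\to S^2$ with $J$-holomorphic fibers. There are finitely many singular fibers, and each is a tree of spheres which blows down to a $0$-curve \cite{Mc,LZ}. The normalization of a horizontal curve is a branched cover of the base, so the Hurwitz formula applies.
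\end{enumerate}

We identify a ruling with its fiber class $f$. Rulings pull back under blowups. Since $K\cdot f=-2$, a singular fiber with only one $(-1)$-curve contains it with multiplicity at least two.

\subsection{Divisors and twigs}\label{ssec:twigs}
We write $\#B$ for the number of components of a reduced divisor $B$, and `snc' for `simple normal crossing'. A \emph{relation} on $B$ is a null-homologous combination of its components. The relations modulo a prime $p$ form the space $H^1(X\setminus B;\Z/p)$.

Let $F\neq0$ be an effective divisor orthogonal to all its components. Then $F$ is nef and $F^2=0$. A connected reduced divisor whose components are orthogonal to $F$ is either negative definite, or is semidefinite with a one-dimensional kernel and supports a positive multiple of the class $F$. This is Zariski's lemma, whose proof uses only (S1) and the signature of $X$.

A \emph{twig} of an snc divisor $B$ is a chain of spheres $T=T_1+\dots+T_n$ in $B$ which meets $B-T$ in one point, lying on $T_n$. Assume that all $T_i^2\leq -2$. Write $d(T)$ for the determinant of minus the intersection matrix, with $d(0)=1$, and put
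\[\beta_i=d(T_{i+1}+\dots+T_n)/d(T)\in(0,1).\]
The inverse of minus the intersection matrix has positive entries, and its $i$-th diagonal entry is $d(T_1+\dots+T_{i-1})\beta_i\geq\beta_i$.

Suppose that the maximal twigs of $B$ are disjoint and of this kind. Let $\Bk B$ be the sum of the divisors $\sum\beta_iT_i$ over all of them, and let $a^\sharp$ be the projection of a class $a$ to the orthogonal complement of their components. Then
\begin{equation}\label{eq:bark}
(K+B)^\sharp=K+B-\Bk B,\qquad (\Bk B)^2=-\sum_T\frac{d(T-T_1)}{d(T)}.
\end{equation}
For a curve $A\not\subseteq B$ the class $A^\sharp$ is $\Q$-effective, and the description of the inverse matrix gives
\begin{equation}\label{eq:sharp}
(A^\sharp)^2\geq A^2+A\cdot\Bk B .
\end{equation}

\subsection{Rulings}

\begin{lemma}\label{lem:nef}
A primitive nef class $f$ with $f^2=0$ and $K\cdot f<0$ is a ruling.
\end{lemma}

\begin{proof}
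The number $K\cdot f$ is even and $(K-f)\cdot f<0$. By (S2) there is an effective divisor in the class $f$ through every point. Its components are orthogonal to $f$, so each has negative square or is a multiple of $f$. There are only countably many curves of negative square, so some curve has class $f$. By adjunction it is a $0$-curve.
\end{proof}

In a log resolution $(X,D)\to(\PP^2,C)$, not necessarily minimal, $D$ denotes the reduced total transform of $C$.

\begin{lemma}\label{lem:isotopy}
Let $(X,D)\to(\PP^2,C)$ be a log resolution and let $E$ be the proper transform of a rational component of $C$.
\begin{enumerate}[(i)]
\item If $X$ has a ruling with $f\cdot D\leq 2$ for which the horizontal components of $D$ are rational, then $C$ is isotopic to a complex curve.
\item If $X$ has a ruling with $f\cdot E\leq 2$, then $E$ is Cremona equivalent to a line. The same holds if blowdowns turn $E$ into a $(-1)$-curve, or into a $(-2)$-curve on a surface with $K^2=0$.
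\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $H$ be the horizontal part of $D$. A singular fiber contains either two $(-1)$-curves or a multiple one, so it contains a $(-1)$-curve meeting $H$ at most once. Contracting such curves we reach a minimal ruled surface on which $H$ consists of at most two sections, or of a smooth rational bisection, which has square $4$. By elementary transformations we reach the one-point blowup of $\PP^2$, with every component of $H$ equal to or disjoint from the exceptional section.

Add to $H$ this section, all fibers containing images of vertical components of $D$, and all fibers modified on the way. Contracting the section gives a plane curve $C'$, which consists of concurrent lines and at most one further line or smooth conic. It is built by starting with that component, adding the tangent lines (at most two), and then adding the other lines through the common point. By \cite[Proposition 5.1]{GS}, adding a line with one simple tangency, or a transverse line through at most two singular points, preserves uniqueness of the isotopy class. So $C'$ is isotopic to a complex curve.

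On a common blowup, the total transform of $C'$ contains that of $C$. As in \cite[\S 3.4]{GS}, the isotopy lifts to the total transform of $C'$. Blowing down the exceptional curves of $C$ in this family gives an isotopy from $C$ to a complex curve.

(ii) After blowups and blowdowns away from it, a $(-1)$-curve is the exceptional curve over a point of $\PP^2$. A quadratic transformation turns it into a line. So it suffices to turn $E$ into a $(-1)$-curve.

A vertical $E$ becomes a $(-1)$-curve or a $0$-curve after contractions in its fiber. A horizontal $E$ becomes, as in (i), a section of square $-1$ or a sphere of square $4$. Non-negative squares can be lowered by blowing up. Finally, on a surface with $K^2=0$ all roots are Weyl conjugate, so a $(-2)$-curve $E$ has intersection number $1$ with some exceptional class. This class is represented by an exceptional sphere meeting $E$ positively \cite{Mc}, which we blow down.
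\end{proof}

\section{Twisted intersection forms}\label{sec:twisted}

Let $B=\sum B_i\neq 0$ be an snc divisor on $X$ and let $p$ be a prime. Let $L=\sum\theta_iB_i$, with $\theta_i\in\{\frac1p,\dots,\frac{p-1}p\}$, be a $\Q$-divisor whose class is integral. Put $V=X\setminus B$. Sending the meridian of $B_i$ to $\exp(2\pi \sqrt{-1}\,\theta_i)$ defines a character $\chi$ of $H_1(V)$.

\begin{lemma}\label{lem:sign}
Assume that the relations modulo $p$ on $B$ form a one-dimensional space. Then the Hermitian intersection form on $H_2(V;\chi)$ is non-degenerate of rank $e(V)$, and its positive index is $p_a(L)+p_a(B-L)$.
\end{lemma}

\begin{proof}
Let $\zeta$ be a primitive $p$-th root of unity. The twisted cellular complex is defined over $\Z[\zeta]$, and modulo $1-\zeta$ it is the untwisted complex over $\Z/p$. Under this reduction the rank of $\partial_2$ does not increase and the rank of $\partial_1$ drops by one. Hence $\dim H_1(V;\chi)\leq\dim H_1(V;\Z/p)-1=0$.

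The boundary of a regular neighborhood of $B$ is glued from circle bundles, and $\chi$ is non-trivial on their fibers. So the boundary has no twisted homology. By duality the form is non-degenerate and $H_i(V;\chi)=0$ for $i\neq2$. This gives the rank.

Regard $X$ as an orbifold with isotropy $\Z/p$ along each $B_i$. Then $\chi$ is a flat orbifold line bundle, and the index theorem \cite{Ka} gives for the twisted signature the formula (cf.\ \cite{Gi})
\begin{equation}\label{eq:sig}
\sigma(X)-2\sum_i\theta_i(1-\theta_i)B_i^2+\sum_{i<j}(1-2\theta_i)(1-2\theta_j)B_i\cdot B_j.
\end{equation}
The contributions of the curves and of the nodes are evaluated, for $0<a<p$, by
\[\sum_{k=1}^{p-1}\frac{\zeta^{ak}-1}{\sin^2(\pi k/p)}=-2a(p-a),\qquad \sum_{k=1}^{p-1}\zeta^{ak}\frac{1+\zeta^k}{1-\zeta^k}=2a-p,\]
where now $\zeta=\exp(2\pi\sqrt{-1}/p)$. Let $\nu$ be the number of nodes of $B$. Then \eqref{eq:sig} equals $4-e(X)+\nu-2L\cdot(B-L)$. By adjunction
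\begin{equation}\label{eq:euler}
e(X\setminus B)=e(X)+B\cdot (K+B)-\nu,
\end{equation}
so the signature is $2p_a(L)+2p_a(B-L)-e(V)$.
\end{proof}

An embedded sphere in $V$ defines a class in $H_2(V;\chi)$ with the same square. For two $J$-holomorphic spheres the twisted intersection number is bounded in absolute value by the ordinary one. Therefore a negative definite configuration of spheres remains negative definite after twisting. For an snc tree of spheres the classes can be normalized so that the two intersection matrices agree.

\begin{definition}
A \emph{pair of fibers} is an snc divisor $B=B_++B_-$, where $B_\pm$ are disjoint, connected, and are the supports of effective integral divisors $F_\pm$ in the same class $F$. If $m_i$ is the multiplicity of $B_i$ in $F_++F_-$, we put
\[I(X,B)=(K+B)^2+e(X\setminus B)+\sum_{i<j}\frac{\gcd(m_i,m_j)^2}{m_im_j}B_i\cdot B_j.\]
\end{definition}

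No fibration is assumed to exist. By Zariski's lemma the relations on $B$ are the multiples of $F_+-F_-$. The components of $B$ thus span a subspace of rank $\#B-1$ in $F^\perp$, and
\begin{equation}\label{eq:rank}
\rho\geq\#B,\qquad e(X\setminus B)=\rho-\#B+b_1(B).
\end{equation}

\begin{proposition}\label{prop:I}
Let $B$ be a pair of fibers and let $\Gamma\subseteq X\setminus B$ be a negative definite divisor, possibly zero, whose components are embedded spheres. Then $\#\Gamma\leq e(X\setminus B)$. If equality holds then $I(X,B)=0$.
\end{proposition}

\begin{proof}
For real $\lambda$ let $L_\lambda$ be the fractional part of the divisor $\lambda(F_+-F_-)$. For a large prime $p$ and $0<j<p$, Lemma \ref{lem:sign} applies to $L_{j/p}$. The components of $\Gamma$ span a negative definite subspace of dimension $\#\Gamma$, which gives the inequality.

If equality holds then the form is negative definite, so $p_a(L_{j/p})+p_a(L_{1-j/p})=0$. Averaging over $j$ and letting $p\to\infty$ we get $\int_0^1p_a(L_\lambda)\,d\lambda=0$. For integers $a,b$ of the same sign,
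\[\int_0^1\bigl(\{a\lambda\}-\tfrac12\bigr)\bigl(\{b\lambda\}-\tfrac12\bigr)\,d\lambda=\frac{\gcd(a,b)^2}{12ab}.\]
Hence
\[0=12+3K\cdot B+\tfrac32B^2+\tfrac12\sum_i B_i^2+\sum_{i<j}\frac{\gcd(m_i,m_j)^2}{m_im_j}B_i\cdot B_j .\]
The right hand side is $I(X,B)$, by \eqref{eq:euler} and the equalities $12=K^2+e(X)$ and $\sum B_i^2=B^2-2\nu$.
\end{proof}

\section{Minimal models}\label{sec:min}

In this section $B$ and $\Gamma$ are as in Proposition \ref{prop:I}, they are contained in an snc divisor $D$, and
\begin{equation}\label{eq:star}
\#\Gamma=e(X\setminus B).
\end{equation}

\subsection{Fibers of positive genus}

\begin{proposition}\label{prop:pos}
Assume that $K\cdot F\geq 0$ and that $D-B$ has a rational component $S$ with $S\cdot B_+=S\cdot B_-=1$. Then one of the following holds.
\begin{enumerate}[(a)]
\item $X$ has a ruling for which the horizontal part of $B$ consists of two sections, and every rational component $R$ of $D-B$ with $R\cdot B\leq2$ is vertical.
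\item $K\cdot F=0$, and $B_\pm$ blow down to two configurations of Kodaira type $\mathrm I_0^*$ on a surface with $K^2=0$. The relations modulo $2$ on $B$ form a space of dimension at least three.
\end{enumerate}
\end{proposition}

\begin{proof}
By Proposition \ref{prop:I}, $I(X,B)=0$. We successively contract $(-1)$-curves which are disjoint from $B$, which are tips of $B$, or which are components of $B$ meeting exactly two other components, each once. These contractions preserve $K\cdot F$, and they also preserve $I$. In the first two cases $(K+B)^2$ increases by one, and either $e(X\setminus B)$ or the last sum decreases by one. In the third case the invariance is the identity $\frac1{a(a+b)}+\frac1{(a+b)b}=\frac1{ab}$. Until Claim \ref{cl:halphen} we denote the resulting minimal pair again by $(X,B)$.

Since $(K+B)\cdot F_\pm=K\cdot F\geq0$, neither of $B_\pm$ is a chain of spheres. So the maximal twigs of $B$ are as in Section \ref{ssec:twigs}. We call the remaining components of $B$ \emph{central}. Put
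\[\Delta=B-\Bk B,\qquad W=K+\Delta.\]
For a central component $Z$ of genus $g$ we have $W\cdot Z=2g-2+Z\cdot(B-Z)-\sum1/d(T)$, where the sum is over the maximal twigs meeting $Z$. This is non-negative if $Z$ meets another central component. Otherwise it is a positive multiple of $W\cdot F=K\cdot F$. Thus $W\cdot Z\geq0$ in all cases.

\begin{claim}\label{cl:neg}
Let $A\not\subseteq B$ be a curve with $(A^\sharp)^2<0$. Then $W\cdot A\geq0$, with strict inequality if $A$ meets $B$.
\end{claim}

If not, then $A^2<0$ and $K\cdot A<0$, so $A$ is a $(-1)$-curve. By minimality it meets $B$. Then $A\cdot F>0$, so $A$ meets both $B_+$ and $B_-$. From $\Delta\cdot A\leq1$ and $B\cdot A\geq2$ we get $A\cdot\Bk B\geq1$. Now \eqref{eq:sharp} gives $(A^\sharp)^2\geq0$; a contradiction.

\begin{claim}
$W^2\geq0$.
\end{claim}

Assume first that $K\cdot F=0$. By (S2) the class $K+F$ is zero or effective, so $W+F$ is an effective $\Q$-divisor orthogonal to $F$. For each of its components $A$, the class $A^\sharp$ either has negative square or is a multiple of $F$. In both cases $W\cdot A\geq0$. Hence $W^2=W\cdot(W+F)\geq0$.

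Assume now that $K\cdot F>0$ and suppose $W^2<0$. Choose a rational $t>0$ for which $N=W+tF$ has square zero. As $N\cdot F>0$, the class $N$ lies in the closed positive cone, so it is non-negative on curves $A$ with $(A^\sharp)^2\geq0$. On all other curves both $W$ and $F$ are non-negative. So $N$ is nef, and $K\cdot N=-(\Delta+tF)\cdot N<0$.

By Lemma \ref{lem:nef}, $N$ is a multiple of a ruling $f$. The twigs are vertical and $f\cdot F>0$, so $f$ meets a central component of each of $B_\pm$. Then $0=N\cdot f=-2+\Delta\cdot f+tF\cdot f>0$; a contradiction.

\begin{claim}
$W^2=0$, $\rho=\#B$, and each of $B_\pm$ is a tree of spheres with a single central component $Z_\pm$.
\end{claim}

Let $T=T_1+\dots+T_n$ be a maximal twig and put $d_i=d(T_1+\dots+T_i)$. The multiplicities of $T_1,\dots,T_n$ and of the adjacent central component are proportional to $d_0,\dots,d_n$. So the nodes lying on $T$ contribute
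\[\sum_{i=1}^n\frac1{d_{i-1}d_i}=\frac{d(T-T_1)}{d(T)}\]
to $I$. By \eqref{eq:bark} and \eqref{eq:rank},
\[0=I(X,B)=W^2+(\rho-\#B)+b_1(B)+\sum\frac{\gcd(m_i,m_j)^2}{m_im_j},\]
where the sum runs over the nodes between central components. All terms are non-negative, and the claim follows.

\smallskip
The orthogonal complement of the twigs now has signature $(1,1)$. One of its isotropic lines is spanned by $F$. Let $f$ be the primitive class spanning the other one, with $f\cdot F>0$. Then either $W=af$ with $a>0$, or $W=cF$.

\begin{claim}
Statement (a) holds unless $W=cF$ with $c>0$.
\end{claim}

Write $W=af+cF$ with $a\geq0\geq c$. Suppose $f\cdot A<0$ for a curve $A$. Then $A\not\subseteq B$ and $A^\sharp=xf-yF$ with $x\geq0$ and $y>0$. Since $A^\sharp$ is effective, $x>0$. So $(A^\sharp)^2<0$, the curve $A$ meets $B$, and $W\cdot A\leq0$. This contradicts Claim \ref{cl:neg}. Hence $f$ is nef. We have $K\cdot f=cF\cdot f-(Z_++Z_-)\cdot f\leq-2$, so $f$ is a ruling and $Z_\pm$ are sections.

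The twigs have $\rho-2$ components in total, so each singular fiber has exactly one component $A$ outside $B$. It is the only $(-1)$-curve of the fiber, so it is multiple and misses $Z_\pm$. The fiber therefore consists of $A$ and of two twigs $T_\pm$ attached to $Z_\pm$. A fiber with a unique $(-1)$-curve which separates its two components of multiplicity one is a chain. Hence $A$ has multiplicity $d(T_+)$. If $\mu_1,\dots,\mu_n$ are these multiplicities, then $W\cdot Z_+\geq0$ reads $\sum(1-1/\mu_j)\geq2$.

Let $R$ be as in (a) and suppose that its image is horizontal, of degree $k$. Let $\nu_j$ be the number of its branches which meet the twigs of the $j$-th singular fiber. Then $\sum\nu_j\leq2$, and the normalization has at most $\nu_j+(k-\nu_j)/\mu_j$ points over this fiber. The Hurwitz formula gives
\[2k-2\geq\sum_j(k-\nu_j)\Bigl(1-\frac1{\mu_j}\Bigr)>2k-2;\]
a contradiction. So the pullback of $f$ satisfies (a).

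\begin{claim}\label{cl:halphen}
If $W=cF$ with $c>0$ then (b) holds.
\end{claim}

We have $W\cdot Z_\pm=0$, so the twigs of each of $B_\pm$ have determinants $(2,2,2,2)$, $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$. Being semidefinite, $B_\pm$ is then the minimal snc model of a Kodaira fiber $G_\pm$ of type
\[\mathrm I_0^*,\qquad \mathrm{IV}\text{ or }\mathrm{IV}^*,\qquad\mathrm{III}\text{ or }\mathrm{III}^*,\qquad\mathrm{II}\text{ or }\mathrm{II}^*.\]
The central component has multiplicity $2$, $3$, $4$ or $6$ respectively.

Let $X_0$ be the surface obtained by contracting $B_\pm$ onto $G_\pm$. Its canonical class $K_0$ is orthogonal to the components of $G_\pm$, and these span $F^\perp$. So $K_0^2=0$, and $G_\pm$ has class $-n_\pm K_0$ for positive integers $n_\pm$. The Euler characteristics $e_\pm$ of $G_\pm$ add up to $12$, and in every type $W$ is the pullback of
\[K_0+(1-\tfrac{e_+}{12})G_++(1-\tfrac{e_-}{12})G_-.\]
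Since $W\neq0$, we may assume that $n_+$ has a prime divisor $p$.

If $G_+$ has type $\mathrm I_0^*$ then so does $G_-$. The ten components lie in the lattice $K_0^\perp$ of rank nine. We have $K_0^\perp/\Z K_0\cong E_8$ and $E_8/(D_4\oplus D_4)\cong(\Z/2)^2$, so modulo $2$ they span a space of dimension at most seven. This gives (b).

Suppose that $G_+$ has another type. We return to the original surface $X$. Let $G$ be the total transform of $G_+$ and let $L_\lambda$ now be the fractional part of $\lambda G$. Put $\lambda=\lfloor p/2\rfloor/p$. The class of $L_\lambda$ is integral. Its support $B'$ consists of the components of $G$ whose multiplicity is prime to $p$.

The root lattice of $G_+$ has no proper even overlattice, so it is primitive in $E_8$. Hence every relation modulo $p$ on $B_+$ is a multiple of $G$, and Lemma \ref{lem:sign} applies to $V=X\setminus B'$.

Let $\Theta$ be the sum of $S$, $B_-$, $\Gamma$ and the components of $B_+$ disjoint from $B'$. Since $p$ divides $S\cdot G$ and $S\cdot B_+=1$, we have $\Theta\subseteq V$. The twisted intersection matrix of $\Theta-S$ is negative semidefinite. Its kernel is spanned by the class coming from $F_-$, and $S$ pairs non-trivially with this class. So $\Theta$ spans a non-degenerate subspace of $H_2(V;\chi)$ of rank $\#\Theta$ and positive index one.

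We compare this rank with
\[e(V)=\#\Gamma+(\#B_-+1)+\sum_M(\#M+1-M\cdot B'),\]
where $M$ runs over the connected components of the divisor $B_+-B'$. A component of $M$ which meets $B'$ meets it at least twice, because it is orthogonal to $G$. If $M$ has $u\geq 1$ such components, then $\#M+1-M\cdot B'\leq\#M-u$, with equality only if $M\cdot B'=2$. Thus $e(V)\leq\#\Theta$. It follows that $\Theta$ spans $H_2(V;\chi)$, that $M\cdot B'=2$ for every $M$, and that
\begin{equation}\label{eq:odd}
p_a(L_\lambda)+p_a(L_{1-\lambda})=1.
\end{equation}

Let $m\in\{3,4,6\}$ be the multiplicity of $Z_+$ in $G$. If $m=p=3$ then $Z_+$ lies in some $M$ and meets $B'$ three times, which we have just excluded. So $\frac1m<\lambda\leq\frac12$. To contradict \eqref{eq:odd} it remains to show that $p_a(L_t)$ is a constant integer for $\frac1m<t<1-\frac1m$.

This number is unchanged by blowups, so we compute it on the minimal snc model. Since $G$ is orthogonal to $K$ and to its own components, $p_a(L_t)=p_a(-\lfloor tG\rfloor)$ is an integer step function. Its jump at $t$ is the sum of the numbers $1-L_t\cdot M$, taken over the maximal connected subdivisors $M$ of $B_+$ on which $tG$ is integral. For $t$ in our interval each such $M$ meets the rest of $B_+$ exactly twice. Indeed, either $M$ lies inside a twig and misses its tip, or $M$ consists of $Z_+$ and one of the three twigs. So $L_t\cdot M$ is an integer strictly between $0$ and $2$, and there is no jump.
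\end{proof}

\subsection{Rational fibers}

If $K\cdot F<0$ then by Lemma \ref{lem:nef} the class $F$ is a multiple of a ruling, and $B_\pm$ are two of its fibers. This ruling may meet $D$ many times, so we may have to change it.

\begin{proposition}\label{prop:rat}
Assume that $K\cdot F<0$. Let $H=S_1+\dots+S_j$ be a sum of disjoint rational components of $D-B$ with $S_i\cdot B_+=S_i\cdot B_-=1$. Assume that every connected component of $\Gamma$ meets $H$ at most once. Then, after blowing up over $B$ and replacing $B$ by its reduced total transform, there is a ruling with $f\cdot(B+\Gamma+H)\leq2$.
\end{proposition}

\begin{proof}
Let $k_i$ be the degree of $S_i$ for the given ruling. We may assume $\sum k_i\geq3$. Each $S_i$ is totally ramified over $B_\pm$, hence unramified elsewhere. So $H$ meets every other fiber transversally, in components of multiplicity one.

By \eqref{eq:star} each singular fiber other than $B_\pm$ has exactly one component outside $\Gamma$. Contract $(-1)$-curves in $\Gamma$ as long as possible. This keeps $H$ smooth and preserves the assumption on $\Gamma$. If such a fiber stayed singular, its component outside $\Gamma$ would be a multiple $(-1)$-curve with at most two neighbors, and we would get $\sum k_i\leq2$. So all of $\Gamma$ is contracted. Contracting also $B_\pm$ to smooth fibers, we obtain a minimal ruled surface. The images $\bar S_i$ are smooth and disjoint away from the two special fibers.

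Suppose all $k_i=1$. Elementary transformations in the special fibers make $\bar S_1,\bar S_2,\bar S_3$ disjoint. They are then homologous $0$-curves. Any other $\bar S_i$ meets at most two of them, one in each special fiber, hence it meets none. We take $f=\bar S_1$.

Suppose now that $k_1\geq2$. Pass to the cyclic cover of degree $n=\prod k_i$ branched along the special fibers. The $\bar S_i$ lift to sections of a sphere bundle, and a generator $\tau$ of the deck group acts trivially on homology. Write $\langle\ ,\ \rangle_\pm$ for the local intersection numbers of lifts over the two special fibers. In the complex local models these are orders of contact of Puiseux series. So for any three lifts, the two smallest of the three numbers are equal.

Let $\sigma$ be a lift of $\bar S_1$ and put $u_\pm=\langle\sigma,\tau\sigma\rangle_\pm$, so that $\sigma^2=u_++u_-$. If $\tau^a\sigma\neq\sigma$ then $\langle\sigma,\tau^a\sigma\rangle_\pm\geq u_\pm$. These two numbers also add up to $\sigma^2$, so both inequalities are equalities. Hence at each special fiber $\{x=0\}$ the curve $\bar S_1$ has a parametrization
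\[x=t^{k_1},\qquad y=\varphi(x)+t^{a_\pm}+\cdots,\qquad \gcd(k_1,a_\pm)=1,\]
and $u_\pm=na_\pm/k_1$. We get $\bar S_1^2=k_1^2\sigma^2/n=k_1(a_++a_-)$. The minimal log resolution of the union of $\bar S_1$ and the special fibers lowers this square by $k_1a_++k_1a_-$. So it turns $\bar S_1$ into a $0$-curve $f$ which meets the reduced transforms of the special fibers twice in total.

It remains to show that no other $S_i$ meets $f$. If one does, then by symmetry we may assume that it has a lift $\sigma'$ with $\langle\sigma',\sigma\rangle_+>u_+$. Then $\langle\sigma',\tau\sigma\rangle_+=u_+$. Since $\sigma'\cdot\sigma=\sigma'\cdot\tau\sigma$, we get
\[\langle\sigma',\tau\sigma\rangle_->\langle\sigma',\sigma\rangle_-=u_-.\]
Thus over each special fiber $\sigma'$ has contact greater than $u_\pm$ with some lift of $\bar S_1$. This forces $\tau\sigma'\neq\sigma'$ and $\langle\sigma',\tau\sigma'\rangle_\pm=u_\pm$. So the sections $\sigma'$ and $\sigma$ have the same square and are homologous. But $\sigma'\cdot\sigma>u_++u_-=\sigma^2$; a contradiction.
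\end{proof}

\section{Proof of Theorem \ref{thm:1}}\label{sec:proof}

Let $C\subseteq\PP^2$ be a symplectic curve with $r$ components, put $U=\PP^2\setminus C$, and let $(X,D)$ be a log resolution. The integral relations $\theta=\sum m_vD_v$ on $D$ form a lattice $\Lambda$ of rank $r-1$, and
\begin{equation}\label{eq:eU}
\#D=\rho+r-1,\qquad e(U)=2-r+b_1(D).
\end{equation}
A relation, also one modulo $2$, is determined by its coefficients on the components of $C$. Therefore:
\begin{equation}\label{eq:three}
\text{if $B\subseteq D$ is as in Proposition \ref{prop:pos}(b), it contains at least three components of $C$.}
\end{equation}

Fix $\theta\neq0$. Blow up nodes of $D$ at which the coefficients of $\theta$ have opposite signs until none is left. The new curve gets the sum of the two coefficients, so this is the Euclidean algorithm. Over each such node it ends with one curve of coefficient zero, whose two neighbors have coefficients $\pm\gcd(m_v,m_w)$.

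We keep the notation $(X,D)$. Now $\theta=F_+-F_-$, where $F_\pm$ are disjoint effective divisors in the same class $F$. Write
\[D=B+H+\Gamma,\]
where $B$ is the support of $\theta$ and $H$ is the sum of the components with positive intersection with $F$. Each connected component of $B$ supports a multiple of $F$. So it contains a component of $C$ and meets every component of $H$. The divisor $\Gamma$ is disjoint from $B$.

Suppose $B$ has exactly two connected components, i.e.\ it is a pair of fibers. Put
\[\delta=b_1(D)-b_1(B)-(\#H-1).\]
Each component of $H$ joins $B_+$ to $B_-$, so $\delta\geq\sum_{S\leq H}(S\cdot B-2)\geq0$. If $\delta=0$ then, in addition, the components of $H$ are disjoint and each connected component of $\Gamma$ is a tree meeting $H$ once. By \eqref{eq:rank} and \eqref{eq:eU},
\begin{equation}\label{eq:delta}
e(X\setminus B)-\#\Gamma=e(U)-\delta .
\end{equation}

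\begin{proof}[Proof of Theorem \ref{thm:1}]
By Lemma \ref{lem:isotopy} it suffices to find, on some log resolution, a ruling with $f\cdot D\leq2$ for which the horizontal components of $D$ are rational.

By \eqref{eq:eU}, $r\geq2$. Regard the coefficients $m_v$ on the initial resolution as linear forms on $\Lambda$. Fix an open cone $\mathcal O\subseteq\Lambda\otimes\mathbb R$ on which each non-zero form has a constant sign, and take $\theta\in\mathcal O$. All components of $C$ lie in $B$, so $H+\Gamma$ consists of exceptional spheres and is negative definite. Call a node \emph{movable} if its two forms are linearly independent and have opposite signs on $\mathcal O$.

\smallskip
\emph{Case 1: there is a movable node, or $r=2$.} Then $B$ is a pair of fibers. This is clear if $r=2$. Otherwise the component of $H$ over a movable node meets $B$ only twice.

If there is a movable node, we can choose $\theta$ with $K\cdot F\neq0$. Indeed, the number $(K+D)\cdot F_+$ is linear on $\mathcal O$. So is $D\cdot F=H\cdot F_+$, except for the summand $\gamma(\theta)=\sum\gcd(m_v,m_w)>0$ taken over the movable nodes. If $K\cdot F$ always vanished, $\gamma$ would be linear and positive on $\mathcal O$. But take $\theta'\in\Lambda$ such that the determinants $m_v(\theta)m_w(\theta')-m_w(\theta)m_v(\theta')$ are non-zero at all movable nodes. The greatest common divisors for $n\theta+\theta'$ divide these determinants, so $\gamma(n\theta+\theta')$ stays bounded as $n\to\infty$; a contradiction.

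Proposition \ref{prop:I} and \eqref{eq:delta} give $e(U)\geq\delta$. Hence $\delta=0$ and \eqref{eq:star} holds. If $K\cdot F<0$, Proposition \ref{prop:rat} gives the required ruling. If $K\cdot F\geq0$, we apply Proposition \ref{prop:pos}. Alternative (b) is excluded by the choice of $\theta$, or by \eqref{eq:three} if $r=2$. In alternative (a) all of $H+\Gamma$ is vertical, so $f\cdot D=2$.

\smallskip
\emph{Case 2: there is no movable node and $r\geq3$.} The blowups made above, and the divisor $B$, are now the same for all $\theta\in\mathcal O$. So every relation is supported on $B$. By Zariski's lemma $B$ has $r$ connected components $B_1,\dots,B_r$, each containing one component of $C$.

By \eqref{eq:eU}, $b_1(D)\leq r-2$. Two components of $H$ would give $b_1(D)\geq r-1$, so $H$ is a single curve $S$. Since $\sum b_1(B_i+S)\leq r-2$, we may assume that
\[b_1(B_1+S)=b_1(B_2+S)=0,\qquad b_1(B_3+S)\leq1.\]
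In particular $S\cdot B_1=S\cdot B_2=1$, $S\cdot B_3\leq2$, and the components of $B_3$ are rational.

Consider the pair of fibers $B_1+B_2$. The exceptional curves outside $B_1+B_2+S$ are disjoint from it, and their number is $\rho-\#(B_1+B_2)$. By \eqref{eq:rank} they satisfy \eqref{eq:star}. Suppose $K\cdot F\geq0$. By Proposition \ref{prop:pos} and \eqref{eq:three} there is a ruling with $f\cdot F>0$ for which $B_3$ is vertical. This is impossible, because $B_3$ supports a multiple of $F$.

So $K\cdot F<0$ and $F$ is a multiple of a ruling $f$. The only horizontal component of $D$ is $S$. It is totally ramified over $B_1$ and $B_2$, hence unramified over $B_3$. Thus $f\cdot D=f\cdot S=S\cdot B_3\leq2$.
\end{proof}

\section{The Coolidge--Nagata problem}

\begin{proof}[Proof of Theorem \ref{thm:2}]
We use the notation of Section \ref{sec:proof} for $C=\bar E\cup A_1\cup A_2$, and we denote the proper transform of $\bar E$ by $E$. We have $e(U)=1$ and $r=3$. All components of $D$ are spheres, so by \eqref{eq:eU} its dual graph has two independent cycles.

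Delete leaves from this graph repeatedly, and call a vertex \emph{essential} if it has valence at least three in what remains. There are either two essential vertices of valence three or one of valence four. Choose an essential vertex $v$, different from $E$ if possible. Since $\Lambda$ has rank two, there is a relation $\theta\neq0$ with $m_v=0$. Form the decomposition $D=B+H+\Gamma$ for this relation.

We first show that every relation on $B+\Gamma$ is a multiple of $\theta$. If not, then by Zariski's lemma $B+\Gamma$ has three connected components which support multiples of $F$, and each contains exactly one component of $C$. The exceptional divisor over a common point of two components of $C$ then contains a component of $H$. This component meets all three divisors, so the point lies on the third component of $C$ too. Hence $A_1\cap\bar E=A_2\cap\bar E$, contrary to the assumption.

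It follows that $B$ is a pair of fibers and that $\Gamma$ is negative definite. A relation independent of $\theta$ must involve a component of $H$. Intersecting it with $F$, we see that it involves at least two, so $\#H\geq2$.

The essential vertex $v$ lies in $H+\Gamma$, so $\delta\neq0$. By Proposition \ref{prop:I} and \eqref{eq:delta}, $\delta=1$ and \eqref{eq:star} holds. Thus at most one component of $H$ meets $B$ more than twice, and there is a component $S$ of $H$ with $S\cdot B_\pm=1$.

Moreover, if $E\not\subseteq B$ then $E\cdot B\leq2$. Otherwise $E\cdot B=3$ accounts for all of $\delta$. Then $E$ is the only essential vertex in $H+\Gamma$, so $v=E$, and its valence in the pruned graph is three. But in that case there is a second essential vertex, which contradicts the choice of $v$.

Suppose $K\cdot F\geq0$ and apply Proposition \ref{prop:pos}. In alternative (a) the curve $E$ is vertical or a section. In alternative (b) it lies in $B$ by \eqref{eq:three}. So either it is contracted as a $(-1)$-curve, or it becomes a $(-2)$-curve on a surface with $K^2=0$. In each case Lemma \ref{lem:isotopy}(ii) applies.

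Suppose $K\cdot F<0$, so that $F$ is a multiple of a ruling. If $E$ is vertical, we are done by Lemma \ref{lem:isotopy}(ii). Otherwise $E\cdot B_\pm=1$, and the proper transforms of $A_1$ and $A_2$ lie in $B$. Then $\Gamma$ consists of exceptional curves. Because $\bar E$ is cuspidal, $E$ meets each connected component of $\Gamma$ at most once. Proposition \ref{prop:rat}, applied to the single horizontal curve $E$, gives a ruling with $f\cdot E\leq2$, and Lemma \ref{lem:isotopy}(ii) finishes the proof.
\end{proof}

\end{document}
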